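\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Tangencies of Random Sign Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a form of large degree $d$ with independent random coefficients $\pm1$, and let $X\subset\PP^n$ be a fixed smooth projective variety over a number field. We show that, outside an event of probability $\exp(-d^c)$, the hypersurface $f=0$ is tangent to $X$ only at points whose coordinates are zeros and roots of unity.

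We deduce a Bertini theorem with sign coefficients for all smooth complex projective varieties, with the optimal exponent in each dimension. We also obtain the sharp form of a conjecture of Browning and Sawin. For $n\ge2$, a random sign hypersurface in $\PP^n$ is singular with probability $O(d^{-(n+3)})$, and we give an asymptotic formula of this order when $d\equiv3\pmod 4$.
\end{abstract}

\section{Introduction}

Bertini's theorem says that a general hypersurface meets a smooth projective variety transversally. It gives no information about hypersurfaces whose coefficients come from a small fixed set. The tangent hypersurfaces of degree $d$ satisfy an equation whose degree grows with $d$, and such an equation could vanish on a whole discrete cube.

The simplest model in which to study this question is the \emph{random sign form}
\[
f=\sum_{|\alpha|=d}\eps_\alpha x^\alpha\in\Z[x_0,\dots,x_n],
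\]
where the $\eps_\alpha$ are independent and uniform in $\{-1,1\}$, the dimension $n$ is fixed, and $d$ is large. For $n=1$ the picture is well understood. Peled, Sen and Zeitouni \cite{PSZ} found that the probability of a double root is governed by the roots $\pm1$, and Feldheim and Sen \cite{FS} treated more general coefficients. For $n\geq 2$, Browning and Sawin \cite[Conjecture 1.3]{BS} conjectured that $f=0$ is smooth with probability tending to one. Ono and Swaminathan \cite{OS} recently proved this, with failure probability $O(d^{-1/2})$. Their work leaves undetermined both the true rate and the location of the likely singular points.

Our aim is to locate these points, and to do so for tangencies with any smooth variety. The rate then follows from a computation with random walks.

Throughout, a \emph{smooth variety} $X\subset\PP^n$ is a smooth closed subscheme of pure dimension $r\ge1$. We say that $f$ is \emph{tangent} to $X$ at $z\in X$ if the restriction of $f$ to $X$ vanishes to order at least two at $z$. Thus $X\cap\{f=0\}$ is smooth of dimension $r-1$ exactly when there are no tangency points. A point of $\PP^n(\C)$ is \emph{cyclotomic} if the ratio of any two of its non-zero coordinates is a root of unity. In an affine chart we again write $f$ for the dehomogenized form, which has an independent sign on each monomial of degree at most $d$. Implied constants may depend on $X$ and $n$, but never on $d$.

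\begin{theorem}\label{main}
Let $X\subset\PP^n_\C$ be a smooth variety defined over a number field, and let $c=1/(41(n+1)^2)$. For all sufficiently large $d$, the following holds with probability at least $1-\exp(-d^c)$: the form $f$ is tangent to $X$ at no more than $d^{1/20}$ points, and all of them are cyclotomic.
\end{theorem}

Cyclotomic points cannot be left out, since we will see that tangency at such a point can have polynomial probability. If $X$ has no cyclotomic points, then Theorem~\ref{main} gives a smooth section with probability at least $1-\exp(-d^c)$. We have not tried to optimize $c$. It would be interesting to know whether the exceptional probability is exponentially small in $d$.

The proof maps the problem to finite fields twice. Reduction modulo one small prime bounds the length of the scheme of tangency points, and hence their degrees over the number field. Reduction modulo many primes of size about $\exp(d^{1/20})$ then excludes the non-cyclotomic points of small degree. The first step builds on Poonen's sieve \cite{Poonen}, as adapted to signs in \cite{OS}, and adds a bound for multiplicities. The second uses an idea of Konyagin \cite{Kon}, which Breuillard and Varj\'u \cite{BV} combined with an average over primes to study random polynomials in one variable.

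We give the applications first. Section~\ref{s:bertini} proves that a random sign hypersurface is tangent to a smooth complex variety of dimension $r$ with probability $O(d^{-(r+1)/2})$. Section~\ref{s:sing} proves the sharp bound $O(d^{-(n+3)})$ in the Browning--Sawin problem, together with the asymptotic formula. Section~\ref{s:equi} contains an equidistribution lemma for finite rings, and Theorem~\ref{main} is proved in Section~\ref{s:proof}.

\section{A Bertini theorem with sign coefficients}\label{s:bertini}

Poonen \cite{Poonen} proved a Bertini theorem over finite fields, where the limiting probability of a smooth section is less than one. Charles \cite{Charles} and Wang \cite{Wang} proved arithmetic Bertini theorems in which the range of the coefficients grows with the degree. For sign coefficients, the case $X=\PP^n$ is treated in \cite{OS}, and Kozma and Zeitouni \cite{KZ} studied the related problem of common zeros of independent polynomials. The following result applies to every smooth complex variety, including those with no model over a number field.

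\begin{theorem}\label{bertini}
Let $X\subset\PP^n_\C$ be a smooth variety of dimension $r$. Then $X\cap\{f=0\}$ is smooth of dimension $r-1$ with probability $1-O(d^{-(r+1)/2})$. For every $r$, the exponent is the best possible.
\end{theorem}

We need two lemmas, both of which are used again in Section~\ref{s:sing}. The first reduces the problem to finitely many points.

\begin{lemma}\label{finite}
Let $X$ be as in Theorem~\ref{main}, and let $\kappa>0$. There is a finite set $\Sigma$ of cyclotomic points, independent of $d$, such that $f$ is tangent to $X$ at a point outside $\Sigma$ with probability $O_\kappa(d^{-\kappa})$.
\end{lemma}

\begin{proof}
We may assume the conclusion of Theorem~\ref{main}. The tangency points are permuted by the Galois group of the field of definition, so each has degree $O(d^{1/20})$ over $\Q$. Place such a point $z$ in a standard affine chart, and let $m$ be the largest order of a non-zero coordinate. Since Euler's function satisfies $\varphi(m)\ge\sqrt{m/2}$, we have $m\le d^{1/3}$ for large $d$.

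There are $O(m^{2n})$ cyclotomic points with a given $m$. Fix one, and suppose that its coordinate $z_1$ has order $m$. For $0\le a<\varphi(m)$, add up the signs of the monomials $x_1^j$ with $j\equiv a\pmod m$. These sums are independent. Each has at least $\sqrt d$ terms, so it takes any given value with probability at most $d^{-1/4}$. The numbers $z_1^a$ are linearly independent over $\Q$. Hence, given the remaining signs, the equation $f(z)=0$ determines all $\varphi(m)$ sums, and $\Prob(f(z)=0)\le d^{-\varphi(m)/4}$. Finally,
\[
\sum_{m>m_0}m^{2n}d^{-\varphi(m)/4}=O(d^{-\kappa})
\]
when $m_0$ is large in terms of $\kappa$.
\end{proof}

The second lemma concerns the value and gradient of a sign polynomial at $(1,\dots,1)$. For $k\ge1$ put
\[
S_{k,d}=\sum_{\beta\in\Z_{\ge0}^k,\ |\beta|\le d}\eps_\beta\,(1,\beta)\in\Z^{k+1}.
\]
Its characteristic function at $\theta=(\theta_0,\theta')$ is $\psi(\theta)=\prod_\beta\cos(\theta_0+\theta'\cdot\beta)$. Let $M_k$ be the Gram matrix of the functions $1,y_1,\dots,y_k$ for Lebesgue measure on the simplex $\{y_i\ge0,\ \sum y_i\le1\}$.

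\begin{lemma}\label{walk}
There is $c_k>0$ such that, for $d\ge2$ and $\theta\in[-\pi/2,\pi/2]^{k+1}$,
\begin{equation}\label{char}
|\psi(\theta)|\le\exp\bigl(-c_kd^k\min(1,\theta_0^2+d^2|\theta'|^2)\bigr).
\end{equation}
Moreover, $\sup_w\Prob(S_{k,d}=w)=O(d^{-k(k+3)/2})$. The probability that $S_{k,d}=0$ vanishes unless $\sum_\beta(1,\beta)\in2\Z^{k+1}$, and along the degrees satisfying this condition,
\[
\Prob(S_{k,d}=0)\sim(2/\pi)^{(k+1)/2}(\det M_k)^{-1/2}\,d^{-k(k+3)/2}.
\]
\end{lemma}

\begin{proof}
Put $E=d^{-k}\sum_\beta\sin^2(\theta_0+\theta'\cdot\beta)$, so that $|\psi|\le\exp(-d^kE/2)$. We use the inequality $\sin^2(a-b)\le2\sin^2a+2\sin^2b$. Apply it to the terms indexed by $\beta$ and $\beta+he_i$, and sum over $|\beta|\le d/2$. This gives $\sin^2(h\theta_i)=O(E)$ for all integers $1\le h\le d/2$ and all $i\geq1$. Taking the largest such $h$ with $h|\theta_i|\le\pi/2$ yields $\min(1,d^2\theta_i^2)=O(E)$. It follows that $\sin^2(\theta'\cdot\beta)=O(E)$ for every $\beta$. One more application of the inequality, averaged over $\beta$, gives $\theta_0^2=O(E)$. This proves \eqref{char}.

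The vector $S_{k,d}$ lies in the coset $\sum_\beta(1,\beta)+2\Z^{k+1}$. For $w$ in this coset,
\[
\Prob(S_{k,d}=w)=\pi^{-k-1}\int_{[-\pi/2,\pi/2]^{k+1}}e^{-i\theta\cdot w}\psi(\theta)\,d\theta.
\]
The region $\theta_0^2+d^2|\theta'|^2>1$ contributes $O(\exp(-c_kd^k))$. In the remaining region substitute $\theta_0=d^{-k/2}u_0$ and $\theta'=d^{-k/2-1}u'$, which has Jacobian $d^{-k(k+3)/2}$. Then $|\psi|\le\exp(-c_k|u|^2)$, and $\psi$ converges pointwise to $\exp(-u^TM_ku/2)$. The upper bound follows, and dominated convergence gives the asymptotic formula.
\end{proof}

We now describe the first derivatives at a fixed cyclotomic point $z$. Since $f=\pm1$ at the coordinate vertices, only points with at least two non-zero coordinates matter. After permuting coordinates, write
\[
z=(1:z_1:\dots:z_k:0:\dots:0),\qquad k\ge1,
\]
where $z_1,\dots,z_k$ generate the group of $m$th roots of unity. We call $(k,m)$ the \emph{type} of $z$.

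For $\rho\in\{0,\dots,m-1\}^k$ define $W_\rho\in\Z^{n+1}$ as follows. Its entries in positions $0,\dots,k$ are $\sum\eps_\beta(1,\beta)$, summed over the monomials $x^\beta$ in $x_1,\dots,x_k$ with $\beta\equiv\rho\pmod m$. Its entry in position $j>k$ is the sum of the signs of the monomials $x_jx^\beta$ with $\beta\equiv\rho\pmod m$. The vectors $W_\rho$ are independent, and
\begin{equation}\label{jet}
\bigl(f,\ x_1f_{x_1},\dots,x_kf_{x_k},\ f_{x_{k+1}},\dots,f_{x_n}\bigr)(z)=\sum_\rho z^\rho W_\rho .
\end{equation}
Writing $\beta=\rho+m\gamma$ shows that $W_\rho$ is the image, under a fixed invertible linear map, of a vector
\[
W_\rho'=(S_{k,d'},T_{k+1},\dots,T_n).
\]
Here $d'=d/m+O(1)$, each $T_j$ is a sum of $\Theta(d^k)$ signs, and $S_{k,d'},T_{k+1},\dots,T_n$ are independent. Lemma~\ref{walk} therefore gives
\begin{equation}\label{atom}
\sup_w\Prob(W_\rho=w)=O\bigl(d^{-k(k+3)/2-k(n-k)/2}\bigr)=O\bigl(d^{-k(n+3)/2}\bigr).
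\end{equation}

\begin{proof}[Proof of Theorem~\ref{bertini}]
Choose a finitely generated ring $R\subset\C$ over which $X$ has a smooth projective model in $\PP^n_R$. There is a homomorphism from $R$ to a number field \cite[Lemma 7.1]{VWW}. Let $X_0$ be the corresponding fiber. The tangency points of $f$ form a closed subset of the model, so their image in $\operatorname{Spec}R$ is closed. Hence every $f$ that is tangent to $X$ is also tangent to $X_0$, and we may assume that $X$ is defined over a number field.

By Lemma~\ref{finite}, it suffices to bound the probability of tangency at one fixed cyclotomic point $z$. We use a Fourier argument in the style of Hal\'asz \cite{Hal}. Tangency imposes $r+1$ independent linear conditions on the vector \eqref{jet}. Once we fix the signs not appearing in $W'_0$, it confines $W_0'$ to a translate of a fixed subspace $H\subset\C^{n+1}$ of codimension $r+1$. The group $\Z^{n+1}/(H\cap\Z^{n+1})$ is free of rank at least $r+1$. So there is a surjection $\Lambda:\Z^{n+1}\to\Z^{r+1}$ that kills $H\cap\Z^{n+1}$, and tangency prescribes the value of $\Lambda W_0'$.

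By \eqref{char}, the characteristic function of $W_0'$ is at most $\exp(-\Omega(d)\dist(\theta,\pi\Z^{n+1})^2)$ in absolute value. Since $\Lambda$ has an integral right inverse,
\[
\dist(\theta,\pi\Z^{r+1})=O\bigl(\dist(\Lambda^T\theta,\pi\Z^{n+1})\bigr).
\]
Fourier inversion now bounds the probability of any value of $\Lambda W_0'$ by
\[
\int_{[-\pi,\pi]^{r+1}}\exp\bigl(-\Omega(d)\dist(\theta,\pi\Z^{r+1})^2\bigr)\,d\theta=O(d^{-(r+1)/2}).
\]

To see that the exponent is optimal, let $X\subset\PP^{2r+1}$ be the linear space spanned by the vectors $e_{2j}+e_{2j+1}$, $0\le j\le r$. Tangency at $e_0+e_1$ means that one sum of $d+1$ signs and $r$ sums of $2d$ signs all vanish. These sums are independent, so for odd $d$ the probability is $\Theta(d^{-(r+1)/2})$.
\end{proof}

\section{The singularity probability of a sign hypersurface}\label{s:sing}

In this section $X=\PP^n$, so that tangency points are singular points. Let $s_n(d)$ be the probability that the hypersurface $f=0$ is singular. The case $n=1$ was settled by Peled, Sen and Zeitouni.

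\begin{theorem}[\cite{PSZ}]
We have $s_1(d)\sim\frac{8\sqrt3}{\pi}d^{-2}$ along $d\equiv3\pmod4$, and $s_1(d)=o(d^{-2})$ along the other degrees.
\end{theorem}

For $n\ge2$, the bound of Ono and Swaminathan \cite{OS} is $s_n(d)=O(d^{-1/2})$. Theorem~\ref{bertini} already improves this to $O(d^{-(n+1)/2})$, and the following result gives the sharp exponent.

\begin{theorem}\label{sing}
For every $n\ge2$ we have $s_n(d)=O(d^{-(n+3)})$. More precisely,
\[
s_n(d)\sim\frac{96\sqrt3\cdot2^n}{\pi^{(n+1)/2}}\binom{n+1}{3}\,d^{-(n+3)}
\]
along $d\equiv3\pmod 4$, and also along $d\equiv2\pmod4$ if $n=2$. Along all other degrees, $s_n(d)=O(d^{-3(n+3)/2})$.
\end{theorem}

The main term comes from the points with exactly three non-zero coordinates, each equal to $\pm1$. We do not determine the exact order of $s_n(d)$ in the residue classes where this term is absent.

\begin{proof}
By Lemma~\ref{finite} with $\kappa=3(n+3)/2$, we need only consider a fixed finite set of cyclotomic points. Let $z$ have type $(k,m)$. The numbers $z^\rho$ run through all $m$th roots of unity, so we can choose $\varphi(m)$ classes $\rho$ for which they are linearly independent over $\Q$. Given the other classes, the vanishing of \eqref{jet} determines these $\varphi(m)$ vectors $W_\rho$. By \eqref{atom},
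\begin{equation}\label{point}
\Prob(f\text{ is singular at }z)=O\bigl(d^{-k\varphi(m)(n+3)/2}\bigr).
\end{equation}

Points with $k=1$ are never singular. Indeed, the equations $f(z)=f_{x_2}(z)=0$ read
\[
\sum_{j=0}^{d}\pm z_1^j=\sum_{j=0}^{d-1}\pm z_1^j=0.
\]
Subtracting them gives $z_1^d\in2\Z[z_1]$, which is impossible for a root of unity. Points with $k\varphi(m)\ge3$ contribute $O(d^{-3(n+3)/2})$ by \eqref{point}. There remain the $4\binom{n+1}3$ points with $k=2$ and $m\le2$.

Changing the signs of the variables preserves the law of $f$, so each of these points is singular with probability
\[
q=\Prob(S_{2,d}=0)\,\Prob(T=0)^{n-2},
\]
where $T$ is a sum of $\binom{d+1}2$ signs. The entries of $\sum_\beta(1,\beta)$ are $\binom{d+2}2$, $\binom{d+2}3$ and $\binom{d+2}3$. They are all even exactly when $d\equiv2,3\pmod4$. The number $\binom{d+1}2$ is even exactly when $d\equiv0,3\pmod4$. Thus $q=0$ outside the residue classes listed in the theorem. Within those classes we use
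\[
\det M_2=\frac1{24^3}\det\begin{pmatrix}12&4&4\\4&2&1\\4&1&2\end{pmatrix}=\frac1{3456}
\]
together with Lemma~\ref{walk} and Stirling's formula to obtain
\[
q\sim\frac{96\sqrt3}{\pi^{3/2}d^5}\left(\frac2{\sqrt\pi\,d}\right)^{n-2}.
\]
The asserted main term is $4\binom{n+1}3q$. By inclusion--exclusion, it remains to show that two distinct points $z,z'$ of this kind are both singular with probability $o(d^{-(n+3)})$.

Suppose first that they have the same non-zero positions. Then \eqref{jet} holds at both points with the same vectors $W_\rho$, taken modulo $2$. Choose $\rho$ with $z^\rho\ne z'^\rho$. Given the other classes, the two singularities determine both $W_0$ and $W_\rho$, so the probability is $O(d^{-2(n+3)})$.

Otherwise, some coordinate $x_j$ vanishes at $z$ and not at $z'$. Singularity at $z$ does not involve the monomials divisible by $x_j^2$, and $\Theta(d^2)$ of these monomials equal $\pm1$ at $z'$. Given singularity at $z$, the probability that $f(z')=0$ is therefore $O(1/d)$.
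\end{proof}

\section{An equidistribution lemma}\label{s:equi}

From now on $d$ is large, and
\[
D=\lfloor d^{1/8}\rfloor,\qquad L=d^{1/20}.
\]
Tangency at a closed point over a finite field says that $f$ maps to zero in a certain finite ring. We show that this is at most twice as likely as for a uniformly random element. We will use the following theorem of Blanksby and Montgomery.

\begin{theorem}[\cite{BM}]\label{BM}
A non-zero algebraic integer of degree $\delta$ that is not a root of unity has a conjugate of absolute value greater than $1+1/(30\delta^2\log6\delta)$.
\end{theorem}

\begin{lemma}\label{equi}
Let $p$ be an odd prime. Let $A$ be a non-zero quotient of $\F_p[x_1,\dots,x_n]$ with $|A|\le2^D$, in which $x_1$ is a unit. Assume that either
\begin{enumerate}
\item[(i)] $p\le D$, or
\item[(ii)] $A$ is local, and the image of $x_1$ in the residue field has multiplicative order greater than $2D^2$.
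\end{enumerate}
If $d$ exceeds an absolute constant, then $\Prob(f=0\text{ in }A)\le2/|A|$.
\end{lemma}

Case (i) is close to the local estimate in \cite{OS}. Case (ii) adapts Konyagin's argument \cite{Kon,BV} to rings with nilpotents.

\begin{proof}
Write $y$ for the image of $x_1$, and $\|\cdot\|$ for the distance to the nearest integer. Let $\lambda:A\to\F_p$ be a non-zero linear map. The span of the monomials of degree at most $j$ grows strictly with $j$ until it equals $A$, and $\dim A\le D$. So there is a monomial $\mu$ of degree less than $D$ with $\lambda(\mu)\ne0$. Put $u_j=\lambda(\mu y^j)$. We claim that
\begin{equation}\label{window}
\text{among any $2D^4$ consecutive terms, some $u_j$ satisfies }\|u_j/p\|\ge\frac1{D+1}.
\end{equation}

The minimal polynomial of $y$ has degree at most $D$ and non-zero constant term. Hence, for any $a\in A$, a sequence $(\lambda(ay^j))_{j\in\Z}$ with $D$ consecutive zeros is identically zero. Since $u_0\neq0$, this proves \eqref{window} in case (i).

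In case (ii), two of the $2^{D+1}$ subset sums of $1,y,\dots,y^D$ coincide. As $y$ is a unit, we obtain a monic polynomial $P$ of degree at most $D$, with coefficients in $\{0,\pm1\}$, such that $P(0)\ne0$ and $P(y)=0$. In the same way we find such a polynomial $Q_0$ with $Q_0(y^{D^3})=0$. Put $Q(T)=Q_0(T^{D^3})$, and let $G\in\Z[T]$ be the monic greatest common divisor of $P$ and $Q$ over $\Q$.

The complex roots of $Q_0$ have absolute value less than $2$. So each root of $G$ is a non-zero algebraic integer of degree at most $D$, all of whose conjugates have absolute value less than $2^{1/D^3}\le1+D^{-3}$. By Theorem~\ref{BM} it is a root of unity, and its order is at most $2D^2$. Thus $G$ is a (possibly empty) product of cyclotomic polynomials of these orders. By assumption (ii), $G(y)$ is a unit of $A$.

Suppose that \eqref{window} fails on some interval, and lift the $u_j$ in that interval to integers $w_j$ with $|w_j|<p/(D+1)$. Let polynomials act on sequences by the shift. Wherever they are defined, the entries of $Pw$ and $Qw$ are divisible by $p$ and smaller than $p$ in absolute value, so they vanish. Write $G=P_1P+Q_1Q$ over $\Q$, with both summands of degree at most $D^4+D$. Then $Gw$ vanishes at the first $D^4-D\geq D$ indices of the interval. Reducing modulo $p$, we conclude that $\lambda(\mu G(y)y^j)=0$ for all $j$. The inverse of $G(y)$ in the finite ring $A$ is a power of $G(y)$, and hence a polynomial in $y$. So $\lambda(\mu)=0$, a contradiction. This proves \eqref{window}.

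By orthogonality of characters,
\[
\Prob(f=0\text{ in }A)=\frac1{|A|}\sum_\lambda\ \prod_{|\beta|\le d}\cos\frac{2\pi\lambda(x^\beta)}p .
\]
For $\lambda\ne0$, apply \eqref{window} to $2\lambda$ and use $|\cos\pi\tau|\le\exp(-\|\tau\|^2)$. The range $0\le j\le d-D$ contains at least $D^4/3$ disjoint intervals of length $2D^4$. The product is therefore at most $\exp(-D^4/(3(D+1)^2))\le1/|A|$ in absolute value, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

For a smooth variety $Y$ over any base, let $Z_f(Y)$ be the closed subscheme of tangency points. Locally it is defined by $f,\partial_1f,\dots,\partial_rf$, where $\partial_1,\dots,\partial_r$ is a basis of vector fields. Its formation commutes with base change. Over $\F_p$, a closed point $z$ of degree $e$ lies in $Z_f(Y)$ exactly when $f$ vanishes in $\mathcal O_{Y,z}/\mathfrak m_z^2$, a ring with $p^{(r+1)e}$ elements. We will also use the bound $|Y(\F_q)|=O(q^r)$, in which the constant depends only on $n$ and the degree of $Y$ \cite[Lemma 1]{LW}.

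We begin with the small prime. Distinct points in characteristic zero may have the same reduction, so we must count points with multiplicity. Put
\[
t=\lfloor d^{1/(40(n+1)^2)}\rfloor .
\]

\begin{lemma}\label{length}
Fix an odd prime $\ell$ and a smooth variety $Y\subset\PP^n_{\F_\ell}$. With probability $1-O(e^{-t/2})$, the scheme $Z_f(Y)$ is finite and its coordinate ring has dimension at most $L$ over $\F_\ell$.
\end{lemma}

The proof bounds in turn the degrees of the points, their number, and their multiplicities. The first of these steps follows \cite{Poonen,OS}.

\begin{proof}
Cover $Y$ by finitely many affine open sets $U$ with the following property: after permuting coordinates, $U$ lies in the chart $x_0=1$, and $dx_1,\dots,dx_r$ is a basis of its differentials. Let $\partial_1,\dots,\partial_r$ be the dual vector fields. Let $\mathcal B_0$ be the set of monomials that are $\ell$th powers, and for $1\le i\le r$ let $\mathcal B_i$ consist of the monomials $x_i\mu^\ell$. These sets are disjoint. The signs on $\mathcal B_0$ affect none of the derivatives $\partial_jf$. The signs on $\mathcal B_i$ affect only $\partial_if$, and $\partial_i(x_i\mu^\ell)=\mu^\ell$.

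\medskip\noindent\emph{Step 1: degrees.}
Let $V_i\subset U_{\overline{\F}_\ell}$ be the common zero set of $\partial_1f,\dots,\partial_if$. By B\'ezout's inequality, $V_i$ has $O(d^i)$ irreducible components. Fix all signs outside $\mathcal B_i$. This determines $V_{i-1}$. On a component of $V_{i-1}$ of positive dimension, some coordinate $x_j$ is non-constant, so the functions $x_j^{\ell a}$, $0\le a<t$, are linearly independent. Given the other signs, at most one choice of signs for the $t$ monomials $x_ix_j^{\ell a}$ makes $\partial_if$ vanish on that component. By induction on $i$, the set $V_r$ is finite with probability $1-O(d^n2^{-t})$.

Now fix all signs outside $\mathcal B_0$, and suppose that $V_r$ is finite. If $z\in V_r$ has a coordinate $z_j$ of degree at least $t$ over $\F_\ell$, then the elements $z_j^{\ell a}$, $0\le a<t$, are linearly independent over $\F_\ell$. Hence $f(z)=0$ has probability at most $2^{-t}$. We conclude that, with probability $1-O(d^n2^{-t})$, the scheme $Z_f(Y)$ is finite and all its points have degree at most $t^n$.

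\medskip\noindent\emph{Step 2: the number of points.}
No coordinate vertex lies in $Z_f(Y)$, so it is enough to count points in each of the sets $x_ix_j\ne0$. Suppose that the conclusion of Step 1 holds and that one of these sets contains at least $t^n$ geometric points of $Z_f(Y)$. Then it contains a set $\mathcal T$ of closed points of $Z_f(Y)$ whose total degree satisfies $t^n\le\deg\mathcal T\le2t^n$.

For a fixed $\mathcal T$, apply Lemma~\ref{equi}(i) to $\prod_{z\in\mathcal T}\mathcal O_{Y,z}/\mathfrak m_z^2$, which is a quotient of the polynomial ring by the Chinese remainder theorem. This gives
\[
\Prob(\mathcal T\subset Z_f(Y))\le2\ell^{-(r+1)\deg\mathcal T}.
\]
Summing over all finite sets of closed points, we have
\[
\sum_{\mathcal T}\ell^{-(r+1/2)\deg\mathcal T}\le\exp\Bigl(\sum_{e\ge1}|Y(\F_{\ell^e})|\,\ell^{-(r+1/2)e}\Bigr)=O(1).
\]
So the probability that such a $\mathcal T$ exists is $O(\ell^{-t^n/2})$. Outside this event and that of Step 1, $Z_f(Y)$ has $O(t^n)$ geometric points.

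\medskip\noindent\emph{Step 3: multiplicities.}
Put $s=t^{n+1}$, and fix a geometric point $z\in U$. Its completed local ring is $\mathcal O=\overline{\F}_\ell[[y_1,\dots,y_r]]$, where $y_i=x_i-z_i$. Let $\nu_i$ be the length of
\[
\mathcal O/(\partial_1f,\dots,\partial_if,\ y_{i+1},\dots,y_r).
\]
Then $\nu_0=1$, and $\nu_r$ bounds the multiplicity of $Z_f(Y)$ at $z$.

Fix all signs except those of the $s$ monomials $x_i^{\ell a+1}$, $0\le a<s$. This determines the ring
\[
B=\mathcal O/(\partial_1f,\dots,\partial_{i-1}f,\ y_{i+1},\dots,y_r).
\]
The lengths of $B/y_iB$ and $B/(\partial_if)B$ are $\nu_{i-1}$ and $\nu_i$. If $\nu_{i-1}=0$, then $\nu_i=0$. If $0<\nu_{i-1}<\infty$, then $B$ is a complete intersection of dimension one. In that case, for $g\in B$,
\[
\operatorname{length}(B/gB)=\sum_b m_b\,v_b(g),
\]
where $b$ runs over the branches of $B$, $m_b\geq1$ is the multiplicity of the branch, and $v_b$ is the valuation of its normalization. Taking $g=y_i$ shows that there are at most $\nu_{i-1}$ branches.

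Two different choices of the $s$ free signs change $\partial_if$ by a non-zero polynomial in $y_i$ of degree less than $\ell s$. Such a polynomial has valuation less than $\ell s\,v_b(y_i)$. Therefore, for each branch, at most one choice gives $v_b(\partial_if)\ge\ell s\,v_b(y_i)$. It follows that $\nu_i\le\ell s\,\nu_{i-1}$ with conditional probability at least $1-\nu_{i-1}2^{-s}$. By induction,
\[
\Prob\bigl(\nu_r>(\ell s)^r\bigr)\le r(\ell s)^r2^{-s}.
\]
There are $O(\ell^{rt^n})$ geometric points of degree at most $t^n$. Since $s=t^{n+1}$, a union bound shows that $\nu_r\le(\ell s)^r$ at all of them with probability $1-O(e^{-t})$.

\medskip
Outside the three exceptional events, whose total probability is $O(e^{-t/2})$, the coordinate ring of $Z_f(Y)$ has dimension $O(t^ns^r)=O(d^{1/40})$. This is at most $L$ for large $d$.
\end{proof}

Two more known results are needed. The first is a case of the mapping theorem of Vu, Wood and Wood \cite[Theorem 1.1]{VWW}: a finitely generated integral domain of characteristic zero has a homomorphism to $\F_p$ for a set of primes $p$ of positive relative density.

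The second is a consequence of the arithmetic B\'ezout inequality \cite[Corollary 2.11]{KPS}. Write $h$ for the absolute logarithmic Weil height. Suppose that $z$ is an isolated common zero in $\overline{\Q}^{\,n}$ of polynomials of degree at most $\delta$, whose coefficients together have height at most $\eta$. Then each coordinate of $z$ has height $O_n((\eta+1)\delta^n)$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K$ be a number field over which $X$ is defined. Choose $N$ so that $X$ has a smooth projective model in $\PP^n_R$, where $R=\mathcal O_K[1/N]$. Let $\mathcal P$ be the set of odd primes $p$ for which there is a homomorphism $R\to\F_p$. Choose one for each $p\in\mathcal P$, and let $X_p$ be the corresponding fiber.

Fix $\ell\in\mathcal P$, and let $\mathcal G$ be the event that the conclusion of Lemma~\ref{length} holds for $X_\ell$. On $\mathcal G$, consider the tangency scheme over the localization of $R$ at the chosen prime above $\ell$. It is proper and has finite closed fiber, so it is finite. By Nakayama's lemma, the coordinate ring of its generic fiber has dimension at most $L$ over $K$. Thus $f$ has at most $L$ tangency points on $X$, each of degree at most $L$ over $K$.

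Let $\mathcal P_d=\mathcal P\cap[e^L,e^{2L}]$. As $\mathcal P$ has positive relative density, $|\mathcal P_d|\ge e^L$ for large $d$. For $p\in\mathcal P_d$, let $\mathcal E_p$ be the event that $Z_f(X_p)$ contains a closed point of degree at most $L$ having two non-zero coordinates whose ratio has order greater than $2D^2$. For a point $z$ of degree $j\le L$, the ring $\mathcal O_{X_p,z}/\mathfrak m_z^2$ has at most $\exp(2(n+1)L^2)\le2^D$ elements. So Lemma~\ref{equi}(ii) applies in a suitable chart, and
\begin{equation}\label{large}
\Prob(\mathcal E_p)\le\sum_{1\le j\le L}O(p^{rj})\cdot2p^{-(r+1)j}=O(e^{-L}).
\end{equation}

Suppose now that $\mathcal G$ holds and that $f$ has a non-cyclotomic tangency point $z$. Scale one coordinate of $z$ to be $1$, and let $y$ be a non-zero coordinate that is not a root of unity. The field $F=K(z)$ has degree at most $L$ over $K$. In the affine chart, the tangency points are cut out by fixed generators of the ideal of $X$, by $f$, and by the minors of size $n-r+1$ of the Jacobian matrix of these polynomials. These equations have degree $O(d)$ and height $O(\log d)$, and $z$ is an isolated solution. Hence its coordinates have height at most $d^{O(1)}$.

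A non-zero $\gamma\in F$ is a unit at all primes of $F$ above $p$, for all but at most $2[F:\Q]h(\gamma)/\log2$ rational primes $p$. Apply this to the non-zero coordinates of $z$, and to the non-zero numbers $y^m-1$ with $1\le m\le2D^2$. In total, at most $d^{O(1)}$ primes are excluded.

For any other $p\in\mathcal P_d$, reduce $z$ at a prime of $F$ above the chosen prime of $R$. We obtain a point of $Z_f(X_p)$ of degree at most $L$, at which $y$ is non-zero and has order greater than $2D^2$. So $\mathcal E_p$ holds for at least half of the primes in $\mathcal P_d$. By \eqref{large} and Markov's inequality, this happens with probability $O(e^{-L})$.

The conclusion of the theorem therefore fails with probability $O(e^{-t/2})+O(e^{-L})$, which is at most $\exp(-d^c)$ for large $d$.
\end{proof}

\end{document}
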